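# Strongly Polynomial Maximum Flow and Unit-Capacity Min-Cost Flow in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve minimum-cost flow deterministically in $m^{1+o(1)}$ time when either the capacities or the costs are polynomially bounded integers. The other data may be arbitrary reals, and are only added, subtracted and compared. This gives almost-linear strongly polynomial algorithms for maximum flow, the assignment problem and unit-capacity min-cost flow. When both capacities and costs are real, we obtain expected time $m^{1+o(1)}n$.

## 1. Introduction

Karczmarz and Sankowski [KS19] solved unit-capacity min-cost flow on planar multigraphs in $\tilde O((nm)^{2/3}\log C)$ time, and asked whether nearly linear time is possible. For small integers this has been answered. There is a nearly linear algorithm for planar graphs [DGG+22]. General graphs take $m^{1+o(1)}\log U\log C$ time, where $U$ and $C$ bound the capacities and costs [CKL+22, BCK+23].

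These bounds depend on the bit length of the input. Strongly polynomial bounds, which do not, have remained essentially quadratic. Recent work speeds up maximum flow on structured networks [DOSV26] and in parallel [KP26]. Almost-linear time was reached for the special case of shortest paths [HLLZ26].

We work in the comparison–addition model: real inputs may only be added, subtracted and compared. On rational inputs, a polynomial algorithm in this model is strongly polynomial. Graphs have $n$ vertices, $m$ arcs, no isolated vertices and finite capacities.

**Theorem 1.** Suppose that all capacities, or all costs, are integers of absolute value at most $K$, and that the remaining data are arbitrary reals. A minimum-cost circulation can be found deterministically in $m^{1+o(1)}\log(K+2)$ operations.

**Theorem 2.** For arbitrary real capacities and costs, a Las Vegas algorithm finds a minimum-cost circulation in expected time $m^{1+o(1)}n$.

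Instances with demands reduce to circulations by one maximum flow. The table lists the consequences, next to the best earlier bounds known to me (up to logarithmic factors).

| Problem | Previous bound | This paper |
|---|---|---|
| Maximum flow, real capacities | $O(mn)$ [KRT94, Orl13] | $m^{1+o(1)}$ |
| Assignment, real weights | $O(mn+n^2\log n)$ [FT87] | $m^{1+o(1)}$ |
| Unit-capacity min-cost flow, real costs | $O(m(m+n\log n))$, by successive shortest paths with [FT87] | $m^{1+o(1)}$ |
| Shortest paths, real weights of any sign | $m^{1+o(1)}$, randomized [HLLZ26] | $m^{1+o(1)}$, deterministic |
| Min-cost flow, all data real | $O(m\log n\,(m+n\log n))$ [Orl93] | $m^{1+o(1)}n$, randomized |

The last row is an improvement when $m\ge n^{1+\Omega(1)}$. Sparse instances with both kinds of data real remain open.

**Idea.** Classical strongly polynomial algorithms pass through up to $m$ scales, and fix or contract an arc at each [Tar85, Orl93]. Solving every scale afresh takes quadratic time, even with an almost-linear solver. We instead keep one interior point throughout, and repeatedly add the leading digits of the real data to it.

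The key fact is that this addition *decreases* a bounded potential, provided the digits are routed along an approximately shortest representative in the current $\ell_1$ norm. The decrease pays for the routing. A second ingredient keeps the leading digits sparse on average. For real capacities this is Orlin's argument. For real costs it needs a new data structure.

The centering steps come from the $\ell_1$ interior point method of [CKL+22]. Discarding coordinates that become large follows the algorithms for strongly connected components in [CKL+24, BCK+24].

## 2. Cited tools

For a potential $p$ on the vertices, put $(\nabla p)_{(i,j)}=p_j-p_i$. These vectors form the *cut space*. Its orthogonal complement is the *cycle space*. Write $\|x\|_\ell=\sum_e\ell_e|x_e|$. We assume throughout that $m$ is large.

The following results are deterministic. Fix $\gamma_0=m^{o(1)}$, with $\gamma_0\ge\log m$, large enough for all of them on graphs with at most $m^2$ edges. The dynamic structures accept lengths or capacities between $m^{-O(1)}$ and $m^{O(1)}$. They take time $\gamma_0$ per initial edge and amortized time $\gamma_0$ per insertion, deletion or change. Where a source limits the number of updates, we rebuild periodically.

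**(F1) Integer flows** [BCK+23]. A min-cost flow instance with $k$ arcs and $\operatorname{polylog}(m)$-bit integer data can be solved, with optimal potentials, in $k\,m^{o(1)}$ time.

**(F2) Minimum-ratio cycles and cuts** ([CKL+24, §3], [BCK+24, §5]). Let $L$ be the cycle space or the cut space. For changing lengths $\ell$ and gradient $g$, one can maintain an implicit $\Delta\in L$, the value $\langle g,\Delta\rangle$, and a number $N\ge\|\Delta\|_\ell$ with
$$\langle g,\Delta\rangle/N\le\gamma_0^{-1}\min_{0\ne x\in L}\langle g,x\rangle/\|x\|_\ell .$$
One can add $t\Delta$, for $0<t\le1/N$, to a stored vector and read its entries. Given $\epsilon$, the structure reports every arc whose entry has moved by $\epsilon/\ell_e$ since it was last updated or reported, and possibly other arcs. An addition costs amortized time $\gamma_0/\epsilon$. For the cut space, $\Delta=\nabla\mathbf 1_C$ for a vertex set $C$, and the gradient may be specified on vertices.

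**(F3) Neighborhood covers** [CKL+24, Theorem 4.1]. For a bounded-degree graph and a radius $\varrho$, one can explicitly maintain a forest with some marked nodes. Nodes are copies of graph vertices, with at most $\gamma_0$ copies per vertex. Each forest edge copies a graph edge or joins two copies of one vertex. For every ball of radius $\varrho/\gamma_0$, one tree has a marked copy of each vertex of the ball. Marked nodes of a tree are within tree distance $\gamma_0\varrho$.

**(F4) Tree cut sparsifiers** [BCK+24]. One can maintain a tree $T$ on a superset of the vertices, with capacities $u_f$, such that for disjoint vertex sets $V_1,V_2$,
$$\operatorname{mincut}_G(V_1,V_2)\le\operatorname{mincut}_T(V_1,V_2)\le\gamma_0\operatorname{mincut}_G(V_1,V_2).$$
For unit capacities, $T$ can be taken rooted and of depth at most $\gamma_0$ [GRST21].

**(F5) Distances** [KMP24]. One can maintain $\gamma_0$-approximate undirected distances, and list a corresponding path in time $\gamma_0$ per edge.

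**(F6) Expanders** [CGL+20, LR99]. In time $\gamma_0$ per edge, one can delete at most a $\varphi$ fraction of the edges so that every component has conductance at least $\varphi/\gamma_0$. In a graph of conductance $\psi$, multicommodity demands with at most $\deg v$ units at each vertex $v$ have a fractional routing of congestion $O(\psi^{-1}\log m)$.

## 3. A symmetric formulation

Let $L\subseteq\mathbb R^E$ be the cycle space or the cut space of a digraph with $m$ arcs. In the cycle case, assume that some *root* vertex is adjacent to all other vertices. Given $r\in\mathbb R^E$ and $a\in\mathbb Z^E$, assume that both
$$\mathcal Y=\{y\in r+L:\ y\ge0\},\qquad \mathcal Z=\{z\in a+L^\perp:\ z\ge0\}$$
are nonempty. Minimizing $\langle a,y\rangle$ over $\mathcal Y$ and $\langle r,z\rangle$ over $\mathcal Z$ are dual linear programs. A feasible pair is optimal exactly when $\langle y,z\rangle=0$. One of the two vectors is a flow, and the other is a vector of reduced costs.

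**Proposition 3.** If $\|a\|_\infty\le m$, an optimal integral $z$ can be found deterministically in $m^{1+o(1)}$ time.

For the analysis, fix an optimal pair $(y^*,z^*)$ with $z^*$ a vertex. By total unimodularity, $z^*$ is integral and $\|z^*\|_\infty\le\|a\|_1\le m^2$.

The algorithm grows a set $D$ of *dead* arcs, on which $z^*$ will vanish. The other arcs are *live*. Write $x\equiv x'$ if $x-x'\in L+\mathbb R^D$. Congruences remain valid as $D$ grows. Put
$$\Theta(D)=\max\{|\langle s,r\rangle|:\ s\in L^\perp\cap\{0,\pm1\}^E,\ s_D=0\}.$$
These vectors $s$ span $(L+\mathbb R^D)^\perp$. Hence $\Theta(D)=0$ exactly when $r\equiv0$. Also, $\Theta$ is nonincreasing, and $\Theta(D)\le m\max_{e\notin D}|x_e|$ whenever $x\equiv r$.

We use two data structures, constructed in Sections 5 and 6. Only the second handles real numbers.

**Lemma 4.** There is $\gamma=\gamma_0^{O(1)}$, with $\gamma\ge\gamma_0$, such that the following holds for all $\eta,\epsilon\in(0,1)$ with $1/\eta,1/\epsilon=m^{o(1)}$. One can maintain the live entries of a vector $y$, a gradient $g$, and lengths $\ell$ that are zero on $D$ and between $m^{-O(1)}$ and $m^{O(1)}$ elsewhere. One can read $y_e$, change $\ell_e$ or $g_e$, kill $e$, and perform these operations:

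- **Correct** assumes that $g$ is orthogonal to $L\cap\mathbb R^D$. It either certifies that $|\langle g,x\rangle|\le\eta\|x\|_\ell$ for all $x\in L$, or adds to $y$ some $\Delta\in L$ with $\|\Delta\|_\ell\le\epsilon$ and $\langle g,\Delta\rangle\le-\epsilon\eta/\gamma$.
- **Route**$(v)$ takes a vector with $k$ nonzero entries of $\operatorname{polylog}(m)$ bits. It returns a number $N\le\gamma\min\{\|x\|_\ell:x\equiv v\}$.
- **Push**$(h)$ follows Route. It chooses $\rho\equiv v$, supported on live arcs, with $\|\rho\|_\ell\le N$. Let $v'$ be the restriction of $\rho$ to the arcs with $h\ell_e|\rho_e|>\epsilon$, and let $\sigma=\rho-v'$. It adds $h\sigma$ to $y$ and returns $v'$.

Every operation that changes the state *reports* some arcs. An unreported live arc has kept its length, and $y_e$ is within $\epsilon/\ell_e$ of its value at the last report. Route and Push take amortized time $(1+k+hN)m^{o(1)}$. The other operations take amortized time $m^{o(1)}$.

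**Lemma 5.** Let arcs die one at a time. Let $D_t$ be the first $t$ of them, extending the sequence arbitrarily so that $D_t=E$ for $t\ge m$. In total time $m^{1+o(1)}$, one can explicitly maintain $\hat r\equiv r$, supported on live arcs, with the following property. At time $t$, for every integer $j\ge0$,
$$\#\{e:\ |\hat r_e|>Q\,\Theta(D_{t+j})\}\le\beta j .$$
Here $\beta=m^{o(1)}$ and $Q=2^{\operatorname{polylog}m}$.

## 4. Proof of Proposition 3

### 4.1 The algorithm

Set
$$B=2^{\sqrt{\log_2m\,\log_2\gamma}},\quad d=\lceil\log_Bm\rceil,\quad\eta=\gamma^{-3d},\quad\kappa=\eta/\gamma,\quad\epsilon=\gamma^{-5d},\quad\lambda=\lceil4\ln m\rceil .$$
Both $B$ and $\gamma^d$ are $m^{o(1)}$. Let $R$ be the least power of two that is at least $Qm^4$. Let $\zeta$ be the greatest power of two that is at most $m^{-8}$.

Each live arc has a *width* $w_e$ and a *snapshot* $\bar y_e$. Initially $w_e=m^{-4}$ and $y_e=\bar y_e=\lambda w_e$. We use
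$$\ell_e=\frac{\exp(\lambda-\bar y_e/w_e)}{w_e}\quad(e\text{ live}),\qquad g=a-\ell,$$
rounding $\ell_e$ up with relative error at most $\epsilon$.

To **check** a live arc, read $y_e$. If $|y_e-\bar y_e|\ge\epsilon w_e$, *refresh* the arc:

1. Set $\bar y_e\leftarrow y_e$ and $w_e\leftarrow\max(w_e,y_e/\lambda)$.
2. If $w_e>m^2$, kill $e$. In either case update $\ell_e$ and $g_e$.

Arcs reported by these updates are checked too.

**Center** repeats Correct, checking the reported arcs after each step, until it obtains a certificate.

**Advance**$(v,I)$ takes a vector and a real interval. Its effect is to add a vector congruent to $|I|v$ to $y$. If $v$ vanishes on live arcs, it returns. Otherwise let $k$ be the number of nonzero live entries. The call covers $I$ from left to right by intervals $J$, one per *iteration*. Write $J^-$ for the previous iteration of the same call, and $\lfloor x\rfloor_2$ for $x$ rounded down to a power of two. An iteration does the following.

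1. Let $\tilde\ell_e$ be the least value of $\ell_e$ during $J^-$, including its recursive calls. In the first iteration, let $\tilde\ell=\ell$. Temporarily give the structure the lengths $\tilde\ell$, and compute $N_J=\mathrm{Route}(v)$.
2. In the first iteration, let $|J|=\lfloor\epsilon/(BN_J)\rfloor_2$. In later ones, let $|J|=\min\{2|J^-|,\lfloor\epsilon k/(BN_J)\rfloor_2\}$. Division by zero gives $\infty$. Truncate $J$ at the end of $I$.
3. Compute $v'=\mathrm{Push}(|J|)$, which adds a vector $|J|\sigma_J$ to $y$. Restore the lengths, check all arcs reported since step 1 began, and run Center.
4. Call Advance$(v',J)$.

The main algorithm runs Center, and then performs *stages* while $\hat r\ne0$. In stage $s$, put $\mu=\|\hat r\|_\infty$ and $\tau=R/\mu$. Round the entries of $\tau\hat r$ toward zero to multiples of $\zeta$, obtaining $v$. Call Advance$(v,[s-1,s))$.

We keep the values $|\hat r_e|$ in a search tree. Binary long division then finds each nonzero $v_e$ with $\operatorname{polylog}m$ additions and comparisons.

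When $\hat r=0$, use (F1) to find any integral $z\in\mathcal Z$ with $z_D=0$, and return it. This is a feasible-flow or feasible-potential problem with small integer data.

### 4.2 Basic properties

Define
$$\phi_e=\exp(\lambda-y_e/w_e),\qquad\Psi=\sum_{e\text{ live}}(z^*_ey_e+\phi_e).$$

**Moves are small.** A *move* is a step of Correct or a Push. Widths never decrease, and $\bar y_e\le\lambda w_e$. Therefore $\ell_e,\tilde\ell_e\ge1/w_e$ on live arcs, and a move changes $y_e$ by at most $\epsilon w_e$. The checks ensure that $|y_e-\bar y_e|\le4\epsilon w_e$ at all times. Thus $\ell_e=(1\pm O(\epsilon))\phi_e/w_e$, and a move $\Delta$ changes $\Psi$ by at most
$$\langle z^*-\ell,\Delta\rangle+O(\epsilon)\|\Delta\|_\ell,\tag{1}$$
provided $z^*_D=0$.

**The recursion is shallow.** Put $P_J=|J|N_J$. If $v'\ne0$, it has fewer than $P_J/\epsilon\le k/B$ nonzero entries. Hence iterations are nested at most $d$ deep.

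**The clock.** When Advance$(v,I)$ returns at once because $v$ vanishes, we say that the times $t\in I$ *elapse*. Let $\ell^t$ be the lengths at that moment. The last certificate of Center is then valid. By linear programming duality, there is
$$z^t\in a+L^\perp\quad\text{with}\quad|z^t_e-\ell^t_e|\le\eta\ell^t_e\ \text{ for all }e.\tag{2}$$

For a stage with input $v$, put $\xi=\tau y^*+(v-\tau\hat r)$, using $\hat r$ from the start of the stage. Then $\xi\equiv v$ and $\|\xi-\tau y^*\|_\infty\le\zeta$.

Since $v'\equiv v-\sigma_J$, a call nested inside iterations $J_1,\dots,J_i$ has input congruent to $\xi-\sum_{j\le i}\sigma_{J_j}$. In particular, when $t$ elapses,
$$\sum_{J\ni t}\sigma_J\equiv\xi.\tag{3}$$

**Each stage halves $\Theta$.** Integrating (3) shows that a complete stage changes $y$ by a vector congruent to $\xi$. Live entries of $y$ are at most $(\lambda+1)m^2$. If they are also nonnegative, then at the end of the stage
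$$\tau\,\Theta(D)\le m\big((\lambda+1)m^2+\zeta\big)\le m^4/2 .$$
At the start of the stage, $\mu\le Q\,\Theta(D)$ by Lemma 5 with $j=0$. So the stage at least halves $\Theta$. It must therefore kill an arc, and there are at most $m$ stages.

### 4.3 The potential pays for all moves

Let $S$ be the number of steps of Correct so far, and let $P=\sum_JP_J$ over the iterations begun so far.

**Lemma 6.** At all times, (i) $z^*_D=0$, (ii) $y_e\ge2w_e$ on live arcs, and (iii) $\Psi=O(m\log^2m)$. Moreover, $S$, $P$ and the number of refreshes are at most $m^{1+o(1)}$.

*Proof.* We use induction over moves and refreshes, assuming (i), (ii) and $\Psi\le m^2$ at all earlier moments. Since moves are small, all live $y_e$ are still nonnegative.

An arc being killed has $y_e>m^2\ge\Psi\ge z^*_ey_e$. As $z^*_e$ is an integer, it is zero. This proves (i). It also justifies the assumption of Correct, because $\langle g,x\rangle=\langle z^*-\ell,x\rangle$ for $x\in L$. Live lengths lie in $[m^{-2},2m^6]$, as Lemma 4 requires.

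Define
$$\Gamma=\int_{\text{elapsed }t}\|\xi\|_{\ell^t}\,dt,\qquad X_J=\epsilon\sum w_e\,|\text{change in }\ell_e|,\qquad X=\sum_JX_J .$$
The sum defining $X_J$ runs over the refreshes performed so far during $J^-$ and $J$, including their recursive calls. It uses the width just before each refresh.

The value $\tilde\ell_e$ used by $J$ was the value of $\ell_e$ at some moment in $J^-$, or at the start of $J$. From that moment on, $|J||\sigma_{J,e}|\le\epsilon/\tilde\ell_e\le\epsilon w_e$. Hence the lengths $\ell$ at any moment of iteration $J$ satisfy
$$|J|\sum_e|\ell_e-\tilde\ell_e|\,|\sigma_{J,e}|\le X_J,\qquad|J|\,\|\sigma_J\|_\ell\le P_J+X_J.\tag{4}$$

*Step 1: changes in length.* By (4), the total $\ell$-norm of all moves is at most $\epsilon S+P+X$. Before a refresh, the arc $e$ has contributed at least $\epsilon w_e\ell_e\ge\epsilon$ to this total since its previous refresh. So there are at most $S+(P+X)/\epsilon$ refreshes.

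A refresh that does not kill changes $\ell_e$ by $O(\epsilon)\ell_e$. A refresh that kills has $w_e\ell_e\le2$, because $y_e>\lambda w_e$. Each refresh occurs in at most $2d$ of the sums $X_J$. Therefore
$$X\le O(d\epsilon)\,(\epsilon S+P+X+m).\tag{5}$$

*Step 2: routed norm.* Let $J$ be nested inside $J_1,\dots,J_{i-1}$, and suppose it is not the first iteration of its call. Then $|J|\le2|J^-|$, and $\tilde\ell\le\ell^t$ for all $t\in J^-$. The guarantee of Route gives
$$P_J\le2\gamma\int_{J^-}\Big(\|\xi\|_{\ell^t}+\sum_{j<i}\|\sigma_{J_j}\|_{\ell^t}\Big)dt .$$
A first iteration has $P_J\le\epsilon$. If it has a parent, the parent returned $v'\ne0$, so $P_{J_{i-1}}>\epsilon$.

Let $P^{(i)}$ be the part of $P$ at depth $i$, with $P^{(0)}=0$. Summing and using (4),
$$P^{(i)}\le2\gamma\Big(\Gamma+X+\sum_{j<i}P^{(j)}\Big)+P^{(i-1)}+m .$$
By induction on $i$,
$$P\le(2\gamma+2)^d(\Gamma+X+m)\le\gamma^{2d}(\Gamma+X+m).\tag{6}$$

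*Step 3: changes in potential.* By (1), a step of Correct lowers $\Psi$ by at least $\epsilon\kappa/2$. Raising a width from $w$ to $w'$ raises $\Psi$ by at most $\lambda(w'/w-1)\le2\lambda\ln(w'/w)$. These increases total $O(m\log^2m)$. Killing an arc lowers $\Psi$.

By (1) and (4), the Push of iteration $J$ changes $\Psi$ by at most
$$\int_J\langle z^*-\ell,\sigma_J\rangle\,dt+O(\epsilon)(P_J+X_J),$$
where $\ell$ denotes the lengths at the start of $J$.

On the elapsed part of $J$, replace $\ell$ by $z^t$. By (2) and (4), the error is at most $2X_J+\eta(P_J+X_J)$. When $t$ elapses, $z^*-z^t$ is orthogonal to $L+\mathbb R^D$. So (3) and $\langle z^*,y^*\rangle=0$ give the central inequality
$$\sum_{J\ni t}\langle z^*-z^t,\sigma_J\rangle=\langle z^*-z^t,\xi\rangle\le-\tau\langle z^t,y^*\rangle+\zeta\|z^*-z^t\|_1\le-\tfrac12\|\xi\|_{\ell^t}+1 .$$
The last step uses $y^*\ge0$, $z^t\ge\ell^t/2$ and $\zeta\le m^{-8}$.

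At most $d$ iterations have a part that has not elapsed. Each such part contributes at most
$$\epsilon\sum_{e\text{ live}}(z^*_e+\ell_e)w_e\le2\epsilon\Psi_{\max},$$
where the sum is taken just before its Push, and $\Psi_{\max}$ is the largest earlier value of $\Psi$. Altogether,
$$\Psi+\tfrac12\epsilon\kappa S+\tfrac12\Gamma\le O(m\log^2m)+2\eta P+3X+2d\epsilon\Psi_{\max}.\tag{7}$$

*Step 4: combining the bounds.* Since $d\epsilon\gamma^{2d}=o(1)$, inequalities (5) and (6) give
$$X\le O(d\epsilon)\big(\epsilon S+\gamma^{2d}(\Gamma+m)\big).$$
Also $\eta\gamma^{2d}=o(1)$ and $d\epsilon=o(\kappa)$. Hence $2\eta P+3X\le\frac14\epsilon\kappa S+\frac14\Gamma+m$, and (7) becomes
$$\Psi+\tfrac14\epsilon\kappa S+\tfrac14\Gamma\le O(m\log^2m)+\tfrac12\Psi_{\max},$$
with an absolute implied constant. This proves (iii). Then $\phi_e\le m^2$, which proves (ii). The same inequality bounds $S$ and $\Gamma$, and hence $X$, $P$ and the number of refreshes. ∎

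### 4.4 Correctness and running time

By (i), the final feasibility problem has the solution $z^*$. For any solution $z$, the difference $z-z^*$ is orthogonal to $L+\mathbb R^D$, which at the end contains $r$. So $z$ is optimal.

Lemma 6 bounds the cost of Center. Each refresh causes $O(d)$ temporary changes of length. Entries of the vectors $v$ grow by a factor $m^{O(1)}$ per recursion level, so $N_J\le Rm^{O(d)}$ and $\operatorname{polylog}m$ bits suffice.

Consider a call of Advance with $k$ nonzero entries. Each iteration costs $k\,m^{o(1)}$ for Route and Push. Apart from the first and last, an iteration either has $P_J\ge\epsilon k/(2B)$ or doubles the interval length. By the bound on $N_J$, at most $\operatorname{polylog}m$ consecutive iterations double. So the call costs $(k+\sum_JP_J)\,m^{o(1)}$, excluding recursion.

The values $k$ of the recursive calls sum to at most $P/\epsilon$. It remains to sum $k$ over the stages.

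Let $\Theta_s$ be the value of $\Theta$ at the start of stage $s$, and zero after the last stage. Put $H=1+\lceil\log_2(mRQ/\zeta)\rceil=\operatorname{polylog}m$. If $v_e\ne0$ in stage $s$, then
$$|\hat r_e|\ge\zeta\mu/R\ge\zeta\Theta_s/(mR)>Q\,\Theta_{s+H}.$$
By Lemma 5, $k$ is at most $\beta$ times the number of arcs killed in stages $s,\dots,s+H-1$. The sum over all stages is at most $\beta Hm$. This proves Proposition 3. ∎

## 5. Proof of Lemma 4

We store $y$ as the sum of an explicit vector, a part for Correct and a part for Push. The last two report with threshold $\epsilon/4$. We also report an arc whenever its length changes.

Let $\ell_{\min}$ be a fixed inverse-polynomial lower bound on live lengths. Inside the cited structures, we represent length zero by $\ell_{\min}/m^3$. This at most doubles the length of a path, cycle or cut that contains a live arc. Any other path, cycle or cut has length below $\ell_{\min}$, even after multiplication by $\gamma_0^{O(1)}$. So we treat tree-path lengths in (F3), and tree capacities in (F4), as zero when they are below $\ell_{\min}$. The approximation guarantees then hold for the true lengths, up to a factor of two.

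**Correct** is (F2). Every vector of $L$ is a nonnegative combination of $\{0,\pm1\}$-vectors of $L$ that agree with it in sign. Those of true length zero are orthogonal to $g$. So a certificate for the perturbed lengths gives one for the true lengths, losing a factor of two.

**Route for the cycle space.** Reduce the degrees by splitting vertices with edges of length zero. Maintain (F3) for all $O(\log m)$ relevant radii that are powers of two, with the forests stored in dynamic trees.

Call the ends of the arcs in the support of $v$ *terminals*. In each tree, join one marked copy of a terminal to all other marked copies of terminals, using the tree distances as lengths. This gives a graph on the terminals with $k\gamma_0^{O(1)}$ edges that approximates their distances within $O(\gamma_0^2)$. By (F1), find a cheapest flow in this graph with the same vertex imbalances as $v$. Its cost is $N$, and its image on the tree paths is $\rho$.

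To add $h\rho$, use one path update for each tree path of nonzero length. A live arc has at most $c=\gamma_0^{O(1)}$ copies. Give each copy a budget $\epsilon/(4c\ell_e)$, and subtract the absolute amount of every update through it. Path-minimum queries find the exhausted budgets. When a copy is exhausted or removed from its forest, report the arc, move the flow on all its copies to the explicit vector, and reset their budgets. This causes $\gamma_0^{O(1)}$ amortized reports per update, and $O(chN/\epsilon)$ per Push.

**Route for the cut space.** Use $\ell$ as the capacities in (F4). Temporarily set them to zero on the support $A$ of $v$. Let $T'$ be the minimal subtree of $T$ spanning the ends of $A$, which we again call terminals. Compress it to $O(k)$ edges using dynamic trees, giving each compressed path its least capacity. Minimize
$$\sum_{e\in A}\ell_e|v_e+\nabla p_e|+\sum_{f\in T'}u_f|\nabla p_f|\tag{8}$$
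over potentials $p$ on $T'$. This is the dual of a min-cost circulation, so (F1) applies.

The minimum is at most $2\gamma_0\min_{x\equiv v}\|x\|_\ell$. To see this, write any potential on the graph as a combination of the indicators of its level sets, and extend each indicator to $T$ by a minimum tree cut.

We lift $p$ to the graph with the following operation.

> **(★)** For an edge $f$ of $T'$ with $u_f>0$, and $t>0$, we can add $t\nabla\mathbf 1_C$ to a stored vector, with reporting. Here $C$ contains exactly the terminals on a prescribed side of $f$, and its cut has capacity at most $2\gamma_0u_f$. The time is $(1+tu_f)m^{o(1)}$, after $O(|T'|)$ preliminary updates.

To implement (★), use a separate instance of (F2) with zero gradient. Attach a copy of $T'$ at the terminals, with very large polynomial capacities. Delete $f$ from the copy, and put gradients $-1$ and $+1$ on its ends. The structure now holds an approximately minimum cut between these ends. It cuts no large edge, so it splits the terminals as $f$ does. Add it in $O(1+\gamma_0tu_f)$ increments, and then undo the changes to $f$ and the gradient.

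Let $\rho$ be $v$ plus the sum of these cuts, weighted by the jumps $|\nabla p_f|$. An edge with $u_f=0$ induces a cut with no live arc outside $A$, so it needs no update. On $A$ we know $\rho=v+\nabla p$. We adjust those entries explicitly and report them. Take $N$ to be $2\gamma_0$ times the value of (8).

**Finishing Push.** In both cases, first add all of $h\rho$. Every arc with $h\ell_e|\rho_e|>\epsilon$ is reported. Run a second copy of this deterministic part one Push behind the first. Comparing the two gives $\rho_e$ exactly for each reported arc. This identifies $v'$, and we subtract $hv'$ from the explicit vector. ∎

## 6. Proof of Lemma 5

### 6.1 The cycle space

For each component of $(V,D)$ that does not contain the root, choose one arc between the component and the root. Put on that arc the net imbalance of $r$ over the component, with the appropriate sign. This defines $\hat r\equiv r$, and union–find maintains it.

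All but $2j$ components are untouched by the next $j$ deaths. Each untouched component has imbalance at most $\Theta(D_{t+j})$. So $Q=1$ and $\beta=2$ suffice.

### 6.2 Recovering a potential from corrupted differences

For the cut space, we must subtract a vector $\nabla p$ from $r$ so that few entries remain large. We first solve a static version. For edge labels $x$, call $|x_e-\nabla p_e|$ the *discrepancy* of $e$ under $p$.

**Lemma 7.** Let a multigraph have $K\le m^2$ edges with real labels. Let $j$ and $\varphi$ be given, with $1/\varphi=m^{o(1)}$. Suppose an unknown potential $p^\circ$ has discrepancy at most an unknown $\theta$ on all but $j$ edges. In time $Km^{o(1)}$ we can find a potential $p$ and a set $F$ of at most $\varphi K+(\gamma/\varphi)^{O(1)}j$ edges, such that $p$ has discrepancy at most $m^{O(1)}\theta$ outside $F$.

*Proof.* Apply (F6). For each component with $q\ge1$ edges, take a hypercube with between $2q$ and $4q$ points. Map its points to vertices so that each vertex $v$ receives between $\deg v$ and $2\deg v$ points. All cubes have dimension at most $h=O(\log m)$. By (F6), the cube edges can be routed fractionally with congestion $c^*=O(\gamma\varphi^{-1}\log^2m)$.

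We find integral routes by the exponential-length method [AAP93]. Start with unit lengths. Route the cube edges one at a time along simple paths obtained from (F5). Double the length of an edge after every $\lceil2\gamma c^*\rceil$ uses.

Let $\Lambda$ be the total length at any moment. The lengths of the paths chosen so far, measured when they were chosen, sum to at most $\gamma c^*\Lambda$. Hence $\Lambda\le K+\Lambda/2$. The congestion is therefore at most $c=O(\gamma c^*\log m)$, and all paths together have at most $cK$ edges.

Label each cube edge by the signed sum of the labels on its path. Under $p^\circ$, all but $cj$ cube edges have discrepancy at most $K\theta$. So all but $hcj$ squares (two-dimensional faces) have signed label sum at most $4K\theta$ in absolute value. Mark the $hcj$ squares with the largest absolute sums, over all cubes. Every unmarked square obeys the bound.

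We claim that in an $i$-dimensional cube with $s$ marked squares, we can find a potential $\pi$ with discrepancy at most $4iK\theta$ on all but $is$ edges. Split the cube into two facets, and recurse on one that has at most $s/2$ marked squares. Extend $\pi$ across the matching with discrepancy zero. An edge of the other facet obeys the bound if its twin obeys the inductive bound and their square is unmarked. So there are at most $2(i-1)s/2+s=is$ exceptions, which proves the claim.

Thus, in each cube, $\pi-p^\circ$ changes by at most $5hK\theta$ across all but $b$ edges, where the numbers $b$ sum to $O(h^2cj)$. Delete those edges. A set of at most half the points of a cube has at least as many boundary edges as points. So the largest remaining component misses at most $2b$ points. On that component, $\pi-p^\circ$ is constant up to $m^{O(1)}\theta$.

Let $p(v)$ be a median of $\pi$ over the points of $v$. Then $p-p^\circ$ is within $m^{O(1)}\theta$ of that constant, except on vertices of total degree at most $4b$. So at most $\varphi K+O(h^2cj)$ edges have larger discrepancy than claimed. Let $F$ consist of that many edges of largest discrepancy. ∎

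### 6.3 One reduction step

Put $h=\lceil\log_2m\rceil$ and $\bar h=2h+1$. We keep separate instances of (F2) and (F4) for the live graph with unit capacities.

**Lemma 8.** There is $\beta_0=m^{o(1)}$ with the following property. Let a set $A$ of live arcs and an integer $j\ge0$ be given. Suppose that, for some unknown $\theta$ and $Z$ with $|Z|\le j$, we have $|\hat r_e|\le\theta$ outside $A$ and $\Theta(D\cup Z)\le\theta$. In amortized time $(|A|+1)m^{o(1)}$ we can find a set $A'$ and replace $\hat r$ by a congruent vector, such that:

- $|A'|\le|A|/(4\bar h)+\beta_0j$;
- only entries in $A\cup A'$ change;
- afterwards $|\hat r_e|\le m^{O(1)}\theta$ outside $A'$.

*Proof.* Temporarily remove $A$, and let $T$ be the sparsifier, of depth at most $\gamma$. Round its capacities down to integers. The graph cut induced by a tree edge $f$ still has at most $u_f$ arcs.

Let $T'$ be the minimal subtree spanning the ends of $A$. Let $n_f$ count the ends of $A$ below $f$, with multiplicity. Form a multigraph $G'$ from the arcs of $A$, labelled by $\hat r$, and $\min(u_f,n_f)$ copies of each $f\in T'$, labelled zero. By the depth bound, $G'$ has at most $3\gamma|A|$ edges.

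We verify the hypothesis of Lemma 7. Take a spanning forest of the live graph minus $Z$ that contains a spanning forest of the live graph minus $Z\cup A$. Let $\nabla p^\circ$ equal $\hat r$ on its arcs in $A$, and zero on its other arcs. Fundamental cycles show that arcs of $A\setminus Z$ have discrepancy at most $(m+1)\theta$.

The potential $p^\circ$ is constant on each component of the live graph minus $Z\cup A$. By (F4), tree edges of total capacity at most $2\gamma j$ separate all these components from each other. So $p^\circ$ extends to $T$ with jumps only on those edges. It therefore has at most $3\gamma j$ exceptional edges in $G'$.

Apply Lemma 7 with $\varphi=1/(12\gamma^2\bar h)$, obtaining $p$ and $F$. Call $f\in T'$ *broken* if all its copies, possibly none, lie in $F$. The jump of $p$ on an unbroken edge is at most $m^{O(1)}\theta$. Define $p'$ on $T'$ by keeping the jumps of $p$ on the broken edges with $u_f\le n_f$, and setting all other jumps to zero.

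For each kept edge with $u_f>0$, use (★) with $t=1$ and reporting threshold $1/4$. With the second copy described in Section 5, this lists a signed cut of at most $\gamma u_f$ arcs outside $A$. For $u_f=0$, the induced cut has no such arcs. The indicators of these cuts, weighted by the real jumps, define a potential on the graph that agrees with $p'$ on the ends of $A$, up to a constant. Subtract its differences from $\hat r$ on live arcs.

Let $A'$ consist of the listed arcs, the arcs of $A\cap F$, and the arcs of $A$ with an end below a broken edge having $n_f<u_f$. Then $|A'|\le\gamma|F|$, which gives the size bound.

An arc of $A\setminus A'$ has small discrepancy under $p$. On its tree path, the jumps of $p$ and $p'$ differ only at unbroken edges. So its new entry is at most $m^{O(1)}\theta$. Entries outside $A\cup A'$ are unchanged. ∎

### 6.4 The schedule

Keep sets $A_{-h},\dots,A_h$ of live arcs, and let $A_{h+1}$ be all live arcs. At time $t$, rebuild every level $i$ for which $t$ is an integer multiple of $2^i$, in decreasing order of $i$.

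To rebuild level $i$, apply Lemma 8 to $A_{i+1}$ with $j_i=\lfloor2^{i+1}\rfloor$. Let $A_i$ be the output, and add it to every higher set. The sets are thus nested.

By induction, a rebuild of level $i$ outputs at most $4\beta_02^i$ arcs, and always $|A_i|\le4\bar h\beta_02^i$. Indeed, the size bound for $A_{i+1}$ and Lemma 8 give the output bound. During the lifetime of $A_i$, a level $i'\le i$ is rebuilt at most $2^{i-i'}$ times, which gives the size bound. The total time is $m^{1+o(1)}$.

Let $t_i$ be the time of the last rebuild of level $i$. We claim that for a constant $C$,
$$|\hat r_e|\le m^{C(h+1-i)}\,\Theta(D_{t_i+j_i})\qquad\text{for }e\notin A_i .$$
Since $t_i+j_i\le t_{i+1}+j_{i+1}$, Lemma 8 establishes this at each rebuild, with $Z$ the next $j_i$ arcs to die. Rebuilds at lower levels change only entries that lie in, or are added to, $A_i$. This proves the claim.

Take $Q=m^{C\bar h}$. The size bound forces $A_{-h}=\emptyset$, which gives the case $j=0$ of Lemma 5. For $1\le j\le m$, choose $i$ with $j\le2^i<2j$. Then $t+j\le t_i+j_i$, so at most $|A_i|\le8\bar h\beta_0j$ entries exceed $Q\,\Theta(D_{t+j})$. The case $j>m$ is trivial. ∎

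## 7. Proof of Theorem 1

**Larger integers.** Proposition 3 extends to any integral $a$, at the cost of a factor $O(\log(2+\|a\|_\infty))$. Solve the instances $a^{(i)}=\lceil a/2^i\rceil$ for decreasing $i$, starting with one whose entries are in $\{0,1\}$. All of them are feasible.

Let $z$ be optimal for $a^{(i+1)}$, and put $b=2a^{(i+1)}-a^{(i)}\in\{0,1\}^E$. Instance $i$ amounts to minimizing $\langle r,x\rangle$ over $x\in L^\perp$ with $2z-b+x\ge0$. For $b=0$, the point $x=0$ is optimal. By the proximity theorem for totally unimodular systems [CGST86], some optimum for the actual $b$ has $\|x\|_\infty\le m$. So we may replace $2z-b$ by its entrywise minimum with $m$, and apply Proposition 3.

**Removing capacities.** Replace each arc $e=(i,j)$ by a vertex $x_e$ and two uncapacitated arcs. The arc $(i,x_e)$ has cost $c_e$ and carries $f_e$. The arc $(j,x_e)$ has cost zero and carries $u_e-f_e$. Let $f^0$ be the image of the zero circulation. Feasible circulations correspond to the nonnegative vectors in $f^0$ plus the cycle space. The new graph is acyclic, so nonnegative reduced costs exist.

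If the capacities are integers, take $L$ to be the cut space, $a=f^0$ and $r=c$. An optimal $z$ is the required flow.

If the costs are integers, take $L$ to be the cycle space, $r=f^0$ and $a=c$. Add a root with zero-cost arcs to all vertices, and put $r=0$ on them. Every feasible flow vanishes on these arcs. We obtain optimal reduced costs $z$. The optimal flows are the feasible flows supported on $F=\{e:z_e=0\}$, and it remains to find one.

**Recovering the real flow.** We shrink $F$ to a forest by giving cycles nonzero cost, as in isolation arguments for matchings [FGT16]. Let $\nu>0$ be the dimension of the cycle space of $F$.

We first find $\nu/m^{o(1)}$ edge-disjoint undirected cycles. Repeatedly delete vertices of degree at most one, suppress vertices of degree two, and collect loops as cycles. What remains has $n'$ vertices and $m'\ge3n'/2$ edges. The number of collected loops plus $m'$ is at least $\nu$.

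Now scan the edges. For each edge still present, use (F5) to estimate the distance between its ends without it. If the estimate is at most $C\gamma\log m$, collect the resulting cycle and delete it. The final graph has girth above $C\log m$. For a large constant $C$, it therefore has at most $5n'/4$ edges [AHL02]. So at least $m'/6$ edges were collected, in cycles of length $O(\gamma\log m)$.

Give cost one to one arc of each cycle, and cost zero to the rest of $F$. Apply Proposition 3 to $F$ with a root added and the same demands. Replace $F$ by its arcs of reduced cost zero. The new set still supports a feasible flow. Each chosen cycle has nonzero signed cost, so it loses an arc. As the cycles are edge-disjoint, $\nu$ falls by at least their number.

After $m^{o(1)}$ rounds, $F$ is a forest. Its unique flow meeting the demands is nonnegative, and is computed by additions and subtractions. ∎

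**The consequences in the table.** Maximum flow is a circulation with a return arc of cost $-1$. Assignment has unit capacities. A unit-capacity circulation detects a negative cycle. If there is none, send one unit from the source to each reachable vertex, with all capacities $n$. Every arc carrying optimal flow lies on a shortest path, so a search of the support gives a shortest-path tree.

## 8. Proof of Theorem 2

A circulation is *$\varepsilon$-optimal* if some potential gives every residual arc a reduced cost of at least $-\varepsilon$. Equivalently, every residual cycle has mean cost at least $-\varepsilon$. We use the *fixing lemma* [Tar85, GT89]: if $\varepsilon>0$ and such a potential gives an arc a reduced cost of absolute value at least $2n\varepsilon$, then all $\varepsilon$-optimal circulations agree on that arc.

For the analysis, fix an optimal circulation $f^*$ and an optimal potential $p^*$. Let $\omega_e$ be the absolute reduced cost of $e$ under $p^*$.

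We maintain a feasible circulation $f$ and a set $E'$ of *unfixed* arcs. Every optimal circulation agrees with $f$ outside $E'$. All computations below take place in the residual network of $E'$.

Let $-\delta(f)$ be the minimum cost of a circulation in which every residual arc has capacity one. Theorem 1 computes it. The circulation $f$ is $\delta(f)$-optimal. Conversely, $\varepsilon$-optimality implies $\delta(f)\le2m\varepsilon$.

In each round, sample a maximal spanning forest $T$ of $E'$ within total variation distance $1/4$ of uniform. This takes nearly linear time [ALOVV21]. Let $\hat c$ be the costs reduced so as to vanish on $T$. If $\hat c=0$, then $f$ is optimal and we stop.

Put $\Omega=\max_{e\in T}\omega_e$, or zero if $T$ is empty. The algorithm does not know $\Omega$. The reduced costs under $p^*$ differ from $\hat c$ by at most $n\Omega$ on each arc.

**Step 1: find $f$ with $\delta(f)\le\Omega/(4n^2)$.** Let $M$ be the least power of two that is at least $32mn^3$. For $x>0$, round $\hat c/x$ toward zero and clip it to $[-M,M]$, obtaining integer costs $c^x$. Let $f^x$ be the circulation that Theorem 1 returns for them. Call $x$ *good* if $\delta(f^x)\le2mx$.

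Every positive $x\ge x^*:=2n\Omega/M$ is good. Indeed, $f^*$ is $x$-optimal for the costs $xc^x$. Under the same potential, clipped arcs keep their sign and have absolute reduced cost at least $Mx/2$. By the fixing lemma, $f^x$ agrees with $f^*$ on clipped arcs, so these are residual only in the direction of positive cost. Hence every residual arc of $f^x$ has $\hat c$-cost at least its $xc^x$-cost minus $x$. So $f^x$ is $x$-optimal.

Sort the candidates $2^i|\hat c_e|/M$, for $\hat c_e\ne0$ and $0\le i\le\log_2(2M)$. Scaling the costs by $M$ beforehand avoids division. Add a bad sentinel $0$ and a good sentinel $\infty$. Binary search finds consecutive candidates $x'<x''$ with $x'$ bad and $x''$ good. Then $x'\le x^*$, and there are two cases.

- If $x''\le2x^*$, then $\delta(f^{x''})\le4mx^*$.
- Otherwise $x''>2x'$, so $(x',x'')$ avoids every interval $[|\hat c_e|/M,\,2|\hat c_e|]$. Then $c^x$ and $f^x$ are constant for positive finite $x\in[x',x'']$. Letting $x$ decrease to $x^*$ shows that this circulation has $\delta\le2mx^*$.

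Let $f$ be the tested circulation with the least $\delta$. Then $\delta(f)\le4mx^*\le\Omega/(4n^2)$. If $\delta(f)=0$, stop.

**Step 2: fix arcs.** Put $\delta=\delta(f)$. By shortest paths, find a potential under which all residual reduced costs are at least $-\delta$. Call a residual arc *cheap* if its reduced cost is at most $n\delta$. Using strongly connected components, fix every arc that has no residual copy on a cycle of cheap arcs.

This is valid. An optimal circulation differs from $f$ by simple residual cycles of nonpositive cost, and all arcs on such cycles are cheap.

An arc that stays unfixed lies on a residual cycle of cost at most $n^2\delta$. By the fixing lemma applied to $(f^*,p^*)$, every residual arc of $f$ has reduced cost above $-2n\delta$ under $p^*$. So the unfixed arc has $\omega_e\le3n^2\delta<\Omega$.

**The number of rounds.** Order the maximal spanning forests of $E'$ by their largest value of $\omega$. With probability at least $1/4$, at most half of them have a strictly smaller value than $T$. In that case the round either increases the number of components of $E'$, or halves the number of maximal spanning forests.

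Deleting arcs never increases the number of maximal spanning forests, and initially there are at most $(m+1)^n$. So the expected number of rounds is $O(n\log m)$. Each round takes $m^{1+o(1)}$ time. ∎
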